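\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation*}{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\pair}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\textbf{A cohomological approach to the spectral gap of K\"ahler automorphisms and complex H\'enon maps}}
\author{Claude}
\date{Autonomous unpublished manuscript}
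\maketitle

\begin{abstract}
We consider automorphisms of compact K\"ahler manifolds with a dominant dynamical degree, and H\'enon-type automorphisms of $\C^k$. Without assuming uniform hyperbolicity, we construct a Banach space on which the dynamics has a spectral gap and H\"older functions act by multiplication. The space is an anisotropic space of currents, but its definition involves no cones. The contraction comes from the slower growth of forms in the two neighbouring degrees of the de Rham complex. For the measure of maximal entropy we deduce the local limit theorem, the Berry-Esseen bound and large deviations. We also show that the pressure is analytic near the zero potential, and that every small H\"older potential has a unique equilibrium state, which is exponentially mixing.
\end{abstract}

\section{Introduction}

H\'enon maps of $\C^2$ and automorphisms of compact K\"ahler manifolds are the basic examples of invertible holomorphic systems with positive entropy. Pluripotential theory provides a canonical measure of maximal entropy $\mu$. This was shown by E. Bedford, M. Lyubich, J. Smillie and N. Sibony for H\'enon maps and their higher-dimensional analogues \cite{BLS,Si}, and by S. Cantat for surfaces \cite{Ca}. T.-C. Dinh, N. Sibony and H. De Th\'elin \cite{DS2,DTD} treated K\"ahler automorphisms with \emph{simple action on cohomology}, meaning that the action has only one eigenvalue of maximal modulus, counted with multiplicity. The following theorem collects results of Dinh \cite{Di1}, Dinh and Sibony \cite{DS3}, and F. Bianchi and Dinh \cite{BD2,BD3}.

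\begin{theorem}\label{thm_known}
Let $f$ be a H\'enon map of $\C^2$, or an automorphism of a compact K\"ahler manifold with simple action on cohomology. Then $\mu$ is exponentially mixing of all orders for H\"older observables, and these observables satisfy the central limit theorem.
\end{theorem}

Finer statements, such as the local limit theorem or the analyticity of the pressure, require precise asymptotics for
\begin{equation}\label{eq_char}
\int e^{zS_ng}\,d\mu,\qquad S_ng=g+g\circ f+\dots+g\circ f^{n-1},
\end{equation}
with $z$ fixed and $n\to\infty$. Theorem \ref{thm_known} does not give these. The classical way to obtain them is to find a Banach space on which the dynamics has a spectral gap and multiplication by $g$ is bounded \cite{HH}.

Bianchi and Dinh found such a space for endomorphisms of $\PP^k$ \cite{BD1}. It consists of continuous functions, which is impossible for an invertible map, since composition then preserves the oscillation of a function. For Anosov diffeomorphisms one uses the anisotropic spaces of \cite{BKL,GL,BT}, which are built from invariant cones. Our maps have no such cones in general: they may have homoclinic tangencies, sinks or Siegel discs. For smooth diffeomorphisms of real surfaces, J. Buzzi, S. Crovisier and O. Sarig \cite{BCS} obtained a spectral gap on a symbolic extension. To our knowledge, the existence of a suitable space for the maps of Theorem \ref{thm_known} has remained open, as has the local limit theorem.

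Our starting point is the work of D. Galli \cite{Ga}, which extends \cite{BuKL} to all dimensions. He lets an Anosov diffeomorphism act on the whole de Rham complex, completed for norms of the form $\norm{h}+\norm{dh}$. The growth is maximal in one degree and strictly smaller in the two adjacent ones. Since the dynamics commutes with $d$, an eigenvector with a large eigenvalue is closed and is not exact. Hence the top of the spectrum is cohomological.

In \cite{Ga} the gap between degrees is a consequence of hyperbolicity, and it is used to locate eigenvalues once quasi-compactness is known. We show that this gap can itself produce quasi-compactness. For holomorphic maps the gap is a condition on the dynamical degrees, so no cones are needed. This solves the problem above in every dimension (Theorem \ref{thm_gap}). It also yields a thermodynamic formalism for small potentials (Theorem \ref{thm_eq}) and the finer limit theorems (Corollary \ref{cor_limit}).

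Several other ingredients have a known origin. Measuring a current by the closed positive currents that dominate it, and regularizing with kernels controlled by closed positive forms, are ideas of Dinh and Sibony \cite{DS1,DS2}. The Cauchy-Schwarz estimate for mixed bidegrees goes back to \cite{Di2}. Fractional powers of the size of a test object appear in the norms of M. Demers and C. Liverani \cite{DL}. We also use a construction of J.-P. Demailly and M. P\u{a}un \cite{DP}, and an inequality of D. Popovici and J. Xiao \cite{Po,LX}.

Section \ref{sec_setup} fixes the assumptions and states the results. In Section \ref{sec_spaces} we define the spaces and prove quasi-compactness. Section \ref{sec_spectrum} determines the top of the spectrum and relates it to the pressure. The main results are deduced in Section \ref{sec_proofs}, and two technical lemmas are proved in Appendix \ref{app}.

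\begin{notation*}
The letter $C$ stands for positive constants that do not depend on $n$ or on the forms being estimated. Further dependences are shown by subscripts. For $0<\gamma\le1$, $C^\gamma$ is the Banach algebra of complex $\gamma$-H\"older functions on the ambient manifold.
\end{notation*}

\section{Setup and results}\label{sec_setup}

Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $k$, with $\int\omega^k=1$. We consider a biholomorphism $f$ of an open set $X_0\subseteq X$, a compact invariant set $K\subseteq X_0$, and numbers $\lambda_0,\dots,\lambda_k$, in one of two situations.

\medskip\noindent\textit{The compact case.} Here $X_0=K=X$, and
$$\lambda_q=\lim_{n\to\infty}\Big(\int_X (f^n)^*\omega^q\wedge\omega^{k-q}\Big)^{1/n}$$
is the $q$-th dynamical degree. It equals the spectral radius of $f^*$ on $H^{q,q}(X)$, see \cite{DS2}. We assume that some $\lambda_p$ is strictly larger than all the others. Since $\lambda_0=\lambda_k=1$, we have $0<p<k$. For surfaces the assumption just means that the entropy is positive.

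\medskip\noindent\textit{The polynomial case.} Here $X=\PP^k$, $X_0=\C^k$, and $f$ is a polynomial automorphism of H\'enon type. This means that $f$ and $f^{-1}$ have degrees $d_\pm\ge2$ and disjoint indeterminacy sets. For $k=2$ this includes all H\'enon maps. The set $K$ consists of the points with bounded orbit. By \cite{Si}, there is $0<p<k$ with $d_+^p=d_-^{k-p}$, and we put $\lambda_q=\min\{d_+^q,d_-^{k-q}\}$. We use two known facts.
\begin{itemize}
\item[(H1)] There are continuous plurisubharmonic functions $G^\pm\ge0$ on $\C^k$ with $G^\pm\circ f^{\pm1}=d_\pm G^\pm$, such that $\max\{G^+,G^-\}$ is proper and has zero set $K$. The supports of $T_+=(dd^cG^+)^p$ and $T_-=(dd^cG^-)^{k-p}$ both meet $K$. See \cite{Si}.
\item[(H2)] If $h$ and $R$ are smooth forms with compact support in $\C^k$, of bidegrees $(p,p)$ and $(k-p,k-p)$, then $\lambda_p^{-n}\int(f^n)^*h\wedge R\to\pair{T_-}{h}\pair{T_+}{R}$. This is the convergence of the normalized graphs of $f^n$ to $T_+\otimes T_-$. See \cite{DS4}, and \cite{BS} for $k=2$.
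\end{itemize}

In both cases we write
$$\lambda=\lambda_p,\qquad \delta=\max_{q\ne p}\lambda_q<\lambda.$$
For a real continuous function $\varphi$, the pressure $P(\varphi)$ is the supremum of $h_\nu(f)+\int\varphi\,d\nu$ over the invariant probability measures $\nu$ on $K$. A measure that attains the supremum is an equilibrium state. We denote by $\mu$ the measure of maximal entropy, that is, the equilibrium state of $\varphi=0$. Its uniqueness is part of Theorem \ref{thm_eq}.

\subsection{Statement of the results}

\begin{theorem}\label{thm_gap}
Let $f$ be as above and let $0<\gamma\le1$. There exist $\kappa<1$ and a Banach space $\B_\mu$, continuously embedded in the dual of $C^\gamma$, with the following properties.
\begin{enumerate}
\item The measures $\psi\mu$, $\psi\in C^\gamma$, form a dense subspace of $\B_\mu$, and $\norm{\psi h}\le C\norm{\psi}_{C^\gamma}\norm{h}$ for all $h\in\B_\mu$.
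\item The map $\psi\mu\mapsto(\psi\circ f)\mu$ extends to a bounded operator $U$ on $\B_\mu$, and
$$\norm{U^nh-h(1)\mu}\le C\kappa^n\norm{h}.$$
\item For every $g\in C^\gamma$, the essential spectral radius of $gU$ is at most $\kappa\norm{g}_\infty$.
\end{enumerate}
In the compact case, such a space exists for every $\kappa\in\big((\delta/\lambda)^{\gamma/4},1\big)$.
\end{theorem}

In particular, correlations of $C^\gamma$ observables are $O(\kappa^n)$. The exponent $\gamma/4$ should be compared with $\gamma^2/8$ in \cite{DS3}. We do not claim that it is optimal.

\begin{theorem}\label{thm_eq}
Let $0<\gamma\le1$. There is $\epsilon_0>0$ such that $P$ is real analytic on the ball $\norm{\varphi}_{C^\gamma}<\epsilon_0$ of real potentials, and $P(0)=\log\lambda$. Each $\varphi$ in this ball has a unique equilibrium state, and this measure is exponentially mixing for $C^\gamma$ observables. Moreover, every invariant probability measure $\nu$ on $K$ satisfies
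\begin{equation}\label{eq_effective}
\Big|\int\psi\,d\nu-\int\psi\,d\mu\Big|\le C\norm{\psi}_{C^\gamma}\sqrt{\log\lambda-h_\nu(f)}.
\end{equation}
\end{theorem}

A real function $g$ is called \emph{arithmetic} if $e^{itg}\,u\circ f=zu$ holds $\mu$-almost everywhere, for some real $t\neq0$, some $z\in\C$ and some measurable $u$ with $|u|=1$.

\begin{corollary}\label{cor_limit}
Let $g$ be a real H\"older function with $\int g\,d\mu=0$. Then the limit $\sigma^2=\lim\frac1n\int(S_ng)^2d\mu$ exists. If $\sigma>0$, the following hold.
\begin{enumerate}
\item \textup{(Berry-Esseen bound)} Uniformly in $x\in\R$,
$$\mu\{S_ng\le x\sigma\sqrt n\}=\frac1{\sqrt{2\pi}}\int_{-\infty}^xe^{-y^2/2}dy+O(n^{-1/2}).$$
\item \textup{(Local limit theorem)} If $g$ is not arithmetic, then for every bounded interval $J$
$$\lim_{n\to\infty}\ \sup_{x\in\R}\Big|\sigma\sqrt{2\pi n}\ \mu\{S_ng\in x+J\}-|J|\,e^{-x^2/(2n\sigma^2)}\Big|=0.$$
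\item \textup{(Large deviations)} For all small $a>0$,
$$\lim_{n\to\infty}\frac1n\log\mu\{S_ng>na\}=-\sup_{t\in\R}\big(ta-P(tg)+\log\lambda\big)<0.$$
\end{enumerate}
\end{corollary}

\section{Anisotropic Banach spaces of currents}\label{sec_spaces}

Fix $\gamma\in(0,1]$ and $\kappa_0\in\big((\delta/\lambda)^{\gamma/4},1\big)$. We choose $s\in(0,\gamma/2)$, $\rho_+>\lambda$ and $\rho_-\in(\sqrt{\lambda\delta},\lambda)$ so close to $\gamma/2$, $\lambda$ and $\sqrt{\lambda\delta}$ respectively that
\begin{equation}\label{eq_tau}
\tau:=\rho_+^{1-s}\rho_-^{s}<\kappa_0\lambda .
\end{equation}
Note that $s<1/2$ and $\delta<\rho_-<\tau$.

We also fix a smooth function $0\le\chi\le1$ with compact support in $X_0$ and equal to $1$ near $K$. In the compact case $\chi=1$. Put $\chi_n=\prod_{j=0}^{n-1}\chi\circ f^j$ and $\chi_0=1$. The transfer operator and its transpose are
$$\LL h=\chi\,f^*h,\qquad FR=f_*(\chi R).$$
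They preserve smooth forms on $X$, and $\pair{\LL h}{R}=\pair{h}{FR}$ for the pairing $\pair hR=\int_Xh\wedge R$. Their iterates are $\LL^nh=\chi_n(f^n)^*h$ and $F^nR=f^n_*(\chi_nR)$.

\subsection{Dominated test forms}

For an Anosov map one tests a form on admissible leaves. Here we test it on forms dominated by closed positive forms. All forms in this subsection are smooth.

For an $(a,0)$-covector $\eta$, write $[\eta]=i^{a^2}\eta\wedge\bar\eta$. We call an $(a,a)$-form \emph{positive} if at each point it is a sum of such covectors, and we write $S\le S'$ if $S'-S$ is positive. The mass of a positive $(a,a)$-form on $X$ is $m(S)=\int S\wedge\omega^{k-a}$. It is comparable to the $L^1$ norm. If $S$ is closed, the mass depends only on the cohomology class, and it bounds the norm of that class.

\begin{definition}
An $(a,b)$-form $R$ is dominated by positive forms $S$ and $S'$, of bidegrees $(a,a)$ and $(b,b)$, if at each point
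$$R=\sum_j\eta_j\wedge\bar\zeta_j\qquad\text{with}\qquad\sum_j[\eta_j]\le S,\quad\sum_j[\zeta_j]\le S'.$$
We then write $R\prec(S,S')$.
\end{definition}

The following rules are proved in Appendix \ref{app}.

\begin{lemma}\label{lem_rules}
Let $R\prec(S,S')$ and $R_1\prec(S_1,S_1')$.
\begin{itemize}
\item[a)] If $\psi$ is a function with $|\psi|\le c$, and $t>0$, then $\psi R\prec(ctS,ct^{-1}S')$. If $R$ and $R_1$ have the same bidegree, then $R+R_1\prec(S+S_1,S'+S_1')$.
\item[b)] $R\wedge R_1\prec(S\wedge S_1,S'\wedge S_1')$.
\item[c)] Positivity and domination are preserved by holomorphic pullbacks, and by pushforward under a projection $X\times X\to X$.
\item[d)] If $\Omega$ is a K\"ahler form and an $(a,b)$-form $\Psi$ has pointwise norm $|\Psi|_\Omega\le1$, then $\Psi\prec(C\Omega^a,C\Omega^b)$, where $C$ depends only on the dimension.
\end{itemize}
\end{lemma}

For a form $R$ of pure bidegree on $X$, put
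$$M(R)=\inf\sqrt{m(S)m(S')}=\inf\tfrac12\big(m(S)+m(S')\big),$$
where the infima run over all \emph{closed} $S,S'$ with $R\prec(S,S')$. They agree by a). For a general form we add the values of $M$ on its components. By a) and d), $M$ is a norm and $C^{-1}\norm R_{L^1}\le M(R)\le C\norm R_{\infty}$. By b) and d), $M(\xi\wedge R)\le C\norm\xi_\infty M(R)$ for every form $\xi$.

\begin{lemma}\label{lem_growth}
If $R$ has bidegree $(k-a,k-b)$ and compact support in $X_0$, then for every $\epsilon>0$
$$M(f^n_*R)\le C_\epsilon\big(\sqrt{\lambda_a\lambda_b}+\epsilon\big)^nM(R).$$
\end{lemma}

\begin{proof}
Let $R\prec(S,S')$ with $S$ and $S'$ closed. Then $f^n_*R\prec(f^n_*S,f^n_*S')$ on $X_0$. In the compact case, the mass $m(f^n_*S)=\int S\wedge(f^n)^*\omega^a$ is a cup product, so it is at most $C_\epsilon(\lambda_a+\epsilon)^nm(S)$. The same holds for $S'$ with $\lambda_b$, and the lemma follows.

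In the polynomial case, let $\pi_1,\pi_2$ be the two projections of a resolution of the graph of $f^n$. The closed positive current $\pi_{2*}\pi_1^*S$ has integrable coefficients and equals $f^n_*S$ on $\C^k$. Since $S$ is cohomologous to $m(S)\omega^{k-a}$, the mass of this current is
$$m(S)\int_{\C^k}\omega^{k-a}\wedge(f^n)^*\omega^a\le m(S)\lambda_a^n,$$
by B\'ezout's theorem applied to $f^n$ and to $f^{-n}$. Average this current against a smooth approximate identity on the unitary group. We get smooth closed positive forms of the same mass, which converge to $f^n_*S$ uniformly on the support of $f^n_*R$. After adding an arbitrarily small multiple of $\omega^{k-a}$, they are eventually larger than $f^n_*S$ there. We treat $S'$ in the same way.
\end{proof}

The norm $M$ has the right growth, but it need not be small on forms with small support. We therefore mix it with a small amount of the $L^1$ norm. Let $\D_j$ be the space of smooth forms of degree $2k-j$, which we call test forms of \emph{dimension} $j$. Thus $d$ maps $\D_j$ to $\D_{j-1}$. For $\theta\in(0,1)$, define
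$$|R|=\inf\Big\{\sum_iM(R_i)^{1-\theta}\norm{R_i}_{L^1}^\theta\ :\ R=\sum_iR_i\ \text{(a finite sum in }\D_j)\Big\}.$$
This is a norm, and $C^{-1}\norm R_{L^1}\le|R|\le C\norm R_\infty$. A linear map with norm $A_0$ for $M$ and norm $A_1$ for $L^1$ has norm at most $A_0^{1-\theta}A_1^\theta$ for $|\cdot|$.

The operator $F$ is bounded on $L^1$, and $\lambda_a\lambda_b\le\lambda\delta$ unless $a=b=p$. By Lemma \ref{lem_growth}, we can therefore fix $\theta$ so small that
\begin{equation}\label{eq_growth}
|F^nR|\le C\rho_+^n|R|\ \text{ on }\D_{2p},\qquad|F^nR|\le C\rho_-^n|R|\ \text{ on }\D_j\text{ for }j\ne2p.
\end{equation}
This is the gap between degrees. For every form $\xi$ we also have
\begin{equation}\label{eq_wedge}
|\xi\wedge R|\le C\norm\xi_\infty|R|,\qquad|f^n_*(\xi\wedge R)|\le C_{n,\xi}|R|,
\end{equation}
where in the second inequality $\xi$ has compact support in $X_0$.

The next lemma, also proved in Appendix \ref{app}, is the reason for taking $\theta>0$.

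\begin{lemma}\label{lem_smoothing}
There are $r_0>0$ and operators $P_t\colon\D_j\to\D_j$ and $Q_t\colon\D_j\to\D_{j+1}$ with smooth kernels, for $0<t\le r_0$, such that $dP_t=P_td$ and
\begin{gather}
R-P_rR=\int_0^r(dQ_t+Q_td)R\,\frac{dt}t,\label{eq_homotopy}\\
|Q_tR|\le Ct^\theta|R|,\qquad|(dQ_t+Q_td)R|\le C|R|.\label{eq_Q}
\end{gather}
The integral converges in the $C^\infty$ topology.
\end{lemma}

\subsection{Norms and Banach spaces}

Put $N(R)=|R|+|dR|$. For $R\in\D_{2p}$ and $H\in\D_{2p+1}$ we define the weights
$$w(R)=|R|^{1-s}N(R)^{s},\qquad v(H)=|H|^{s}N(H)^{1-s}.$$

\begin{definition}
For a current $h$ of degree $2p$, set
$$\norm h=\sup_{R\in\D_{2p}}\frac{|\pair hR|}{w(R)}+\sup_{H\in\D_{2p+1}}\frac{|\pair h{dH}|}{v(H)},\qquad\norm h_{\mathrm{weak}}=\sup_{R\in\D_{2p}}\frac{|\pair hR|}{N(R)},$$
with suprema over nonzero test forms. The currents with $\norm h<\infty$ form a Banach space. We denote by $\B$ the closure of the smooth $2p$-forms in it.
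\end{definition}

The second term of $\norm h$ is a norm of $dh$, as in the spaces $\mathcal C^{p,q,l}$ of \cite{Ga}. We have $\norm h_{\mathrm{weak}}\le\norm h$, and $\norm h\le C(\norm h_\infty+\norm{dh}_\infty)$ for smooth $h$.

\begin{lemma}\label{lem_mult}
Let $2s<\gamma'\le1$. Multiplication of smooth forms by $\psi\in C^{\gamma'}$ extends to an operator on $\B$ of norm at most $C_{\gamma'}\norm\psi_{C^{\gamma'}}$.
\end{lemma}

\begin{proof}
Suppose first that $\psi$ is smooth, with $\norm\psi_\infty\le1$ and $\norm{d\psi}_\infty\le B$, where $B\ge1$.  We claim that $\norm{\psi h}\le CB^{2s}\norm h$.

By \eqref{eq_wedge}, $w(\psi R)\le CB^sw(R)$, which settles the first term of the norm. For the second, let $|H|=1$ and $A=N(H)$, so that $v(H)=A^{1-s}$. If $A\le B$, then
$$w(\psi\,dH)\le CAB^s\le CB^{2s}A^{1-s}.$$
If $A\ge B$, we write $\psi\,dH=d(\psi H)-d\psi\wedge H$. Since $2s<1$,
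$$v(\psi H)\le CA^{1-s},\qquad w(d\psi\wedge H)\le CBA^s\le CB^{2s}A^{1-s}.$$
This proves the claim.

By mollification, any $\psi$ in the unit ball of $C^{\gamma'}$ is a sum $\sum_{j\ge0}\psi_j$ of smooth functions with $\norm{\psi_j}_\infty\le C2^{-j\gamma'}$ and $\norm{d\psi_j}_\infty\le C2^{j(1-\gamma')}$. By the claim, the corresponding operators have norms $O(2^{-j(\gamma'-2s)})$, so their sum converges.
\end{proof}

Taking $2s<\gamma'<\gamma$, we see that multiplication by $\psi\in C^\gamma$ is a norm limit of multiplications by smooth functions bounded by $\norm\psi_\infty$. In particular $\B$ is a module over $C^\gamma$.

\begin{lemma}\label{lem_compact}
The unit ball of $\B$ is totally bounded for $\norm\cdot_{\mathrm{weak}}$.
\end{lemma}

\begin{proof}
Let $R\in\D_{2p}$. By \eqref{eq_Q} we have $N(Q_tR)\le CN(R)$. Since $dQ_tdR=(dQ_t+Q_td)dR$, we also have $N(Q_tdR)\le C|dR|$. Hence
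\begin{equation}\label{eq_weights}
v(Q_tR)\le Ct^{\theta s}N(R),\qquad w(Q_tdR)\le Ct^{\theta(1-s)}|dR|.
\end{equation}
Let $P_r'$ be the transpose of $P_r$. Then \eqref{eq_homotopy} gives $\norm{h-P_r'h}_{\mathrm{weak}}\le Cr^{\theta s}\norm h$. As $P'_r$ has a smooth kernel, it maps the unit ball of $\B$ to a $C^2$-bounded set of smooth forms. Such a set is totally bounded, by the Arzel\`a-Ascoli theorem.
\end{proof}

\subsection{Quasi-compactness of the transfer operator}

\begin{theorem}[Lasota-Yorke inequality]\label{thm_LY}
There is $C>0$ such that, for every $n\ge1$, every smooth $\psi$ with $\norm\psi_\infty\le1$ and every $h\in\B$,
$$\norm{\psi\LL^nh}\le C\tau^n\norm h+C_{n,\psi}\norm h_{\mathrm{weak}}.$$
\end{theorem}

\begin{proof}
We write $C'$ for constants that depend on $n$ and $\psi$. The transpose of $\psi\LL^n$ is $WR=F^n(\psi R)$. It satisfies
$$dW=Wd+E,\qquad ER=f^n_*\big(d(\psi\chi_n)\wedge R\big),\qquad dE=-Ed,$$
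and $|ER|\le C'|R|$ by \eqref{eq_wedge}.

Let $R\in\D_{2p}$, with $|R|=1$ and $N(R)=A$. Since $dR$ has dimension $2p-1$, \eqref{eq_growth} gives
$$|WR|\le C\rho_+^n,\qquad N(WR)\le C\rho_-^nA+C'.$$
If $A$ exceeds a threshold depending on $n$ and $\psi$, the term $C'$ can be absorbed, and $w(WR)\le C\tau^nA^s=C\tau^nw(R)$. Below the threshold, $|\pair h{WR}|\le C'\norm h_{\mathrm{weak}}$, while $w(R)\ge1$. This bounds the first term of the norm.

Now let $H\in\D_{2p+1}$, with $|H|=1$ and $N(H)=A$. We have $W\,dH=dWH-EH$, and
$$|WH|\le C\rho_-^n,\qquad N(WH)\le C\rho_+^nA+C',\qquad w(EH)\le C'A^s.$$
For large $A$ this gives $v(WH)\le C\tau^nA^{1-s}$. Because $s<1/2$, it also gives $w(EH)\le\tau^nA^{1-s}$. Thus $|\pair h{W\,dH}|\le C\tau^nv(H)\norm h$. For the remaining values of $A$ we have $N(W\,dH)\le C'$, and we use the weak norm again.
\end{proof}

In particular $\LL$ is bounded on $\B$. For $\psi\in C^\gamma$ we have
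\begin{equation}\label{eq_comm}
\LL^n(\psi h)=(\psi\circ f^n)\,\LL^nh,\qquad\psi\,\LL h=\LL\big((\psi\circ f^{-1})h\big).
\end{equation}
In the polynomial case, the compositions are understood to be cut off outside a large enough ball. These identities are clear for smooth $h$, and they extend by density.

\begin{corollary}\label{cor_ess}
For $g\in C^\gamma$, the essential spectral radius of $g\LL$ on $\B$ is at most $\tau\norm g_\infty$.
\end{corollary}

\begin{proof}
We may assume $\norm g_\infty=1$. By \eqref{eq_comm}, $(g\LL)^n=g_n\LL^n$ for some $g_n\in C^\gamma$ with $\norm{g_n}_\infty\le1$. Choose a smooth $\psi$, with $\norm\psi_\infty\le1$, such that $(g_n-\psi)\LL^n$ has norm at most $\tau^n$. Theorem \ref{thm_LY} yields
$$\norm{(g\LL)^nh}\le C\tau^n\norm h+C_n\norm h_{\mathrm{weak}}.$$
Hennion's theorem \cite{He} says that such inequalities bound the essential spectral radius by $\tau$, provided the unit ball is totally bounded for the weak norm. This is Lemma \ref{lem_compact}.
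\end{proof}

\section{Cohomology and the spectrum of the transfer operator}\label{sec_spectrum}

We first prove the following statement, and then identify the leading eigenvalue of the weighted operators.

\begin{proposition}\label{prop_gap}
There are $T\in\B$, $\ell\in\B^*$ and $\kappa\in[\kappa_0,1)$ such that $\LL T=\lambda T$, $\ell\circ\LL=\lambda\ell$, $\ell(T)=1$ and
$$\norm{\lambda^{-n}\LL^nh-\ell(h)T}\le C\kappa^n\norm h.$$
Moreover $\ell(\omega^p)\pair T{\omega^{k-p}}\ne0$. In the compact case one can take $\kappa=\kappa_0$.
\end{proposition}

\subsection{The compact case: connection with de Rham cohomology}

Here $\LL=f^*$ and $F=f_*$ commute with $d$. The next lemma is the argument of \cite{Ga}, in our setting.

\begin{lemma}\label{lem_derham}
Let $z$ be an eigenvalue of $\LL$ on $\B$ with $|z|>\tau$, and let $E_z$ be its generalized eigenspace. Then every element of $E_z$ is closed, and the natural map $E_z\to H^{2p}(X,\C)$ is injective.
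\end{lemma}

\begin{proof}
By Corollary \ref{cor_ess}, $E_z$ has finite dimension. Fix $\tau<\tau_1<|z|$. Each $h\in E_z$ can be written $h=\LL^nh_n$, with $h_n\in E_z$ and $\norm{h_n}=O(\tau_1^{-n})$. For $H\in\D_{2p+1}$, \eqref{eq_growth} gives
$$|\pair h{dH}|\le\norm{h_n}\,v(F^nH)\le C\tau^n\norm{h_n}\,v(H)\longrightarrow0.$$
So $h$ is closed.

Next we claim that every exact current $u\in\B$ satisfies
\begin{equation}\label{eq_exact}
|\pair uR|\le C\norm u\,|dR|.
\end{equation}
Indeed, $u$ vanishes on closed test forms. Let $G=d^*\Delta^{-1}$, where $\Delta^{-1}$ is the Green operator of Hodge theory. The form $P_{r_0}R-GP_{r_0}dR$ is closed, so \eqref{eq_homotopy} gives
$$\pair uR=\pair u{GP_{r_0}dR}+\int_0^{r_0}\pair u{Q_tdR}\frac{dt}t.$$
We have $\norm{GP_{r_0}dR}_{C^1}\le C\norm{dR}_{L^1}$, and the integral is controlled by \eqref{eq_weights}. This proves \eqref{eq_exact}.

If $h\in E_z$ is exact, so is $h_n$. Hence $|\pair hR|=|\pair{h_n}{F^nR}|\le C\rho_-^n\norm{h_n}\,|dR|\to0$, and $h=0$.
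\end{proof}

The action on cohomology turns out to be simple automatically. The proof rests on the sharp reverse Khovanskii-Teissier inequality \cite{Po,LX}, whose short proof we recall. J. Xie \cite{Xi} has used inequalities of this kind to study degree growth.

\begin{lemma}\label{lem_simple}
The number $\lambda$ is an algebraically simple eigenvalue of $f^*$ on $H^{2p}(X,\C)$. All other eigenvalues have modulus at most $\delta$.
\end{lemma}

\begin{proof}
Let $a+b=2p$ and $a\ne b$. By Lemma \ref{lem_growth} and Poincar\'e duality, the spectral radius on $H^{a,b}$ is at most $\sqrt{\lambda_a\lambda_b}\le\delta$. It remains to study $H^{p,p}$.

Let $\alpha$ and $\beta$ be closed strictly positive forms of bidegrees $(p,p)$ and $(k-p,k-p)$, and let $\Omega$ be a K\"ahler form. Then
\begin{equation}\label{eq_rKT}
\int\Omega^k\int\alpha\wedge\beta\le\binom kp\int\alpha\wedge\Omega^{k-p}\int\Omega^p\wedge\beta.
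\end{equation}
Indeed, the same inequality holds pointwise without the integral signs. In a unitary coframe it reads $\operatorname{tr}(AB)\le\operatorname{tr}A\operatorname{tr}B$, for positive Hermitian matrices $A$ and $B$. By Yau's theorem we may change $\Omega$ within its class so that $\Omega^k$ is a constant multiple of $\alpha\wedge\beta$. We then take square roots, integrate, and apply the Cauchy-Schwarz inequality.

Fix $\delta<\delta_1<\lambda$. Put $b_n(\alpha,\beta)=\int(f^n)^*\alpha\wedge\beta$ and $D_n=b_n(\omega^p,\omega^{k-p})$. Let $\alpha$ and $\beta$ be closed real forms uniformly close to $\frac12\omega^p$ and $\frac12\omega^{k-p}$. Take $\Omega=(f^n)^*\omega+\omega$. Expanding its powers and using $\alpha\le\omega^p$, $\beta\le\omega^{k-p}$, we find
\begin{gather*}
\int\Omega^k\ge\binom kpD_n,\qquad\int(f^n)^*\alpha\wedge\Omega^{k-p}\le b_n(\alpha,\omega^{k-p})+C\delta_1^n,\\
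\int\Omega^p\wedge\beta\le b_n(\omega^p,\beta)+C\delta_1^n.
\end{gather*}
Both values of $b_n$ here are at most $D_n$, and $\delta_1^n\le CD_n$. So \eqref{eq_rKT}, applied to $(f^n)^*\alpha$ and $\beta$, gives
$$e_n(\alpha,\beta):=b_n(\alpha,\beta)-\frac{b_n(\alpha,\omega^{k-p})\,b_n(\omega^p,\beta)}{D_n}\le C\delta_1^n.$$
Since $e_n(\omega^p-\alpha,\beta)=-e_n(\alpha,\beta)$, we get $|e_n(\alpha,\beta)|\le C\delta_1^n$.

The classes of such $\alpha$ and $\beta$ span $H^{p,p}$ and $H^{k-p,k-p}$. Hence $(f^n)^*$ acts on $H^{p,p}$ as an operator of rank one, up to an error $O(\delta_1^n)$. It follows that the spectral radius on $\bigwedge^2H^{p,p}$ is at most $\lambda\delta$. Thus there is exactly one eigenvalue $z$ of modulus $\lambda$, counted with multiplicity, and the others have modulus at most $\delta$. Finally $0<D_n=cz^n+O(\delta_1^n)$, where $c\ne0$ because $D_n^{1/n}\to\lambda$. This forces $z=\lambda$.
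\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_gap} in the compact case]
By the two lemmas, the only possible eigenvalue of $\LL$ in $\{|z|>\tau\}$ is $\lambda$, with algebraic multiplicity at most one. The sequence $D_n=\pair{\LL^n\omega^p}{\omega^{k-p}}$ has growth rate $\lambda$. So $\lambda$ is an eigenvalue, and $\ell(\omega^p)\pair T{\omega^{k-p}}\neq0$. The estimate follows from \eqref{eq_tau}.
\end{proof}

\subsection{The polynomial case}

We use an elementary fact. Consider a finite sum $\sum_zz^nq_z(n)$, with $|z|\ge1$ and nonzero polynomials $q_z$. If it is bounded in $n$, then every $z$ has modulus one and every $q_z$ is constant. If it converges, then only $z=1$ occurs.

\begin{proof}[Proof of Proposition \ref{prop_gap} in the polynomial case]
Suppose that $x$ and $f^{n-1}x$ lie in $\supp\chi$. By (H1), both $G^\pm(f^jx)$ are $O(2^{-n_0})$ for $n_0\le j<n-n_0$. If $n_0$ is large, it follows that $\chi(f^jx)=1$ for these $j$. Hence, for $n\ge2n_0$,
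$$\chi_n=\chi_{n_0}\cdot(\chi'\circ f^n),\qquad\chi'=\chi_{n_0}\circ f^{-n_0}.$$
For smooth $h$ and $R$ we obtain
$$\lambda^{-n}\pair{\LL^nh}R=\lambda^{-n}\int(f^n)^*(\chi'h)\wedge\chi_{n_0}R\longrightarrow\pair{T_-}{\chi'h}\pair{T_+}{\chi_{n_0}R}.$$
Here we used (H2) for the $(p,p)$-component of $h$, and Lemma \ref{lem_growth} for the other components. The limit is a bilinear form of rank one, and by (H1) it is positive on $(\omega^p,\omega^{k-p})$.

By Corollary \ref{cor_ess}, the left-hand side is a sum $\sum_zz^nq_z(n)$ as above, up to a term that tends to zero. Smooth forms are dense in $\B$, and test forms separate the points of $\B$. So $1$ is the only eigenvalue of $\lambda^{-1}\LL$ of modulus at least one, it has no Jordan block, and its spectral projector has rank one. This proves the proposition.
\end{proof}

\subsection{Leading eigenvalue and pressure}

The family $\LL_\varphi=e^\varphi\LL$ depends analytically on $\varphi\in C^\gamma$. We apply analytic perturbation theory to Proposition \ref{prop_gap}. For small $\norm\varphi_{C^\gamma}$, it gives a simple eigenvalue $\Lambda(\varphi)$, with right and left eigenvectors $T_\varphi$ and $\ell_\varphi$. They are analytic in $\varphi$ and reduce to $\lambda$, $T$ and $\ell$ at $\varphi=0$. Moreover $\ell_\varphi(T_\varphi)=1$ and
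\begin{equation}\label{eq_perturb}
\norm{\Lambda(\varphi)^{-n}\LL_\varphi^nh-\ell_\varphi(h)T_\varphi}\le C\kappa_1^n\norm h,
\end{equation}
with $C$ and $\kappa_1<1$ independent of $\varphi$.

In the polynomial case, the restriction of $f$ to a large ball extends to a $C^\infty$ diffeomorphism of $X$, by the disc theorem. We may therefore apply results on smooth maps of compact manifolds to orbits that stay near $\supp\chi$.

The next proposition is a weighted form of the theorems of M. Gromov \cite{Gr} and Y. Yomdin \cite{Yo}.

\begin{proposition}\label{prop_pressure}
If $\varphi\in C^\gamma$ is real and small enough, then $P(\varphi)=\log\Lambda(\varphi)$.
\end{proposition}

\begin{proof}
By continuity $\ell_\varphi(\omega^p)\pair{T_\varphi}{\omega^{k-p}}\ne0$. So the positive numbers
$$Z_n=\pair{\LL^n_\varphi\omega^p}{\omega^{k-p}}=\int\chi_ne^{S_n\varphi}(f^n)^*\omega^p\wedge\omega^{k-p}$$
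are asymptotic to a nonzero multiple of $\Lambda(\varphi)^n$. In particular $\Lambda(\varphi)>0$. We may also assume that $e^{\norm\varphi_\infty}\rho_-\le\Lambda(\varphi)$. Fix $\epsilon>0$. For small $\eta$, the function $S_n\varphi$ varies by at most $\epsilon n$ on every dynamical ball $B_n(x,\eta)$.

\medskip\noindent\textit{STEP 1: $\log\Lambda(\varphi)\le P(\varphi)$.}\\
We use Yomdin's local estimate \cite{Yo}. If $\eta$ is small and $V$ ranges over a $C^\infty$-bounded family of discs, then the volume of $f^n(V\cap B_n(x,\eta))$ is at most $C_\epsilon e^{\epsilon n}$, uniformly in $x$. In a chart, $\omega^{k-p}\le C\sum_{|I|=k-p}[dz_I]$. Applying the estimate to the discs $\{z_I=\text{const}\}$ and using Fubini's theorem, we get
$$\int_{B_n(x,\eta)}\chi_n\,(f^n)^*\omega^p\wedge\omega^{k-p}\le C_\epsilon e^{\epsilon n}.$$
Let $Y_n$ be a maximal $(n,\eta)$-separated subset of $\supp\chi_n$. Then
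$$Z_n\le C_\epsilon e^{2\epsilon n}\sum_{x\in Y_n}e^{S_n\varphi(x)}.$$
Misiurewicz's proof of the variational principle \cite[Section 20.2]{KH} gives an invariant measure $\nu$ such that $h_\nu(f)+\int\varphi\,d\nu$ is at least the upper growth rate of this sum. This measure is a limit of averages along the orbit segments of $Y_n$. So it is carried by $\supp\chi$, and hence by $K$. Therefore $\log\Lambda(\varphi)\le P(\varphi)+2\epsilon$.

\medskip\noindent\textit{STEP 2: $P(\varphi)\le\log\Lambda(\varphi)$.}\\
Let $Y\subseteq K$ be $(n,\eta)$-separated. Consider the complex submanifold $\{(x,fx,\dots,f^nx)\}$ of $X_0^{n+1}$, with the product metric. The ambient balls of radius $\eta/2$ centred at its points over $Y$ are disjoint. By Lelong's inequality, each meets the submanifold in volume at least $c_\eta>0$, independently of $n$, see \cite{Gr}. For small $\eta$ we have $\chi_n=1$ on these pieces. Thus
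\begin{equation}\label{eq_gromov}
\sum_{x\in Y}e^{S_n\varphi(x)}\le C_\eta e^{\epsilon n}\int\chi_ne^{S_n\varphi}\Big(\sum_{i=0}^n(f^i)^*\omega\Big)^k.
\end{equation}
The integral is a sum of $(n+1)^k$ terms
$$I=\int\chi_ne^{S_n\varphi}(f^{i_1})^*\omega\wedge\dots\wedge(f^{i_k})^*\omega,\qquad0\le i_1\le\dots\le i_k\le n.$$
Put $a=i_{k-p}$ and $b=i_{k-p+1}$. We bound $\varphi\circ f^j$ by $\norm\varphi_\infty$ for $j\notin[a,b)$, and change variables by $f^a$. This gives
$$I\le e^{(n-b+a)\norm\varphi_\infty}\pair{\LL_\varphi^{b-a}h}R,$$
where
$$R=f^a_*\Big(\chi_a\bigwedge_{j\le k-p}(f^{i_j})^*\omega\Big),\qquad h=\chi_{n-b}\bigwedge_{j>k-p}(f^{i_j-b})^*\omega.$$

We have $R=\omega\wedge F^{a-i_{k-p-1}}(\cdots\omega\wedge F^{i_1}1)$. In this expression $F$ acts $a$ times, always in dimensions at least $2p+2$. So $|R|\le C\rho_-^a$, by \eqref{eq_growth} and \eqref{eq_wedge}. The form $dR$ is a sum of $a$ similar expressions, in which one factor $F$ is replaced by $f_*(d\chi\wedge\cdot)$. The other factors still act in dimensions at least $2p+1$. Hence $w(R)\le N(R)\le Cn\rho_-^a$.

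Similarly, for a test form $R'\in\D_{2p}$,
$$\pair h{R'}=\int F^{n-i_k}\big(\omega\wedge\cdots F^{i_{k-p+2}-b}(\omega\wedge R')\big).$$
Here $F$ acts $n-b$ times, in dimensions at most $2p-2$. So $|\pair h{R'}|\le C\rho_-^{n-b}|R'|$. For $H\in\D_{2p+1}$, the number $\pair h{dH}=-\int dh\wedge H$ is a sum of $n-b$ similar expressions, with one factor $F$ replaced as before. In them $F$ acts in dimensions at most $2p-1$. Hence $\norm h\le Cn\rho_-^{n-b}$.

By \eqref{eq_perturb} we conclude that
$$I\le Cn^2\big(e^{\norm\varphi_\infty}\rho_-\big)^{n-b+a}\Lambda(\varphi)^{b-a}\le Cn^2\Lambda(\varphi)^n.$$
Together with \eqref{eq_gromov} and the variational principle, this gives $P(\varphi)\le\log\Lambda(\varphi)+\epsilon$.
\end{proof}

\section{Proofs of Theorems \ref{thm_gap} and \ref{thm_eq} and of Corollary \ref{cor_limit}}\label{sec_proofs}

\begin{proof}[Proof of Theorem \ref{thm_eq}]
By Proposition \ref{prop_pressure}, $P$ is analytic near zero and $P(0)=\log\lambda$. Equilibrium states exist, because the entropy of a $C^\infty$ map is upper semicontinuous in the measure \cite{Ne}.

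Let $\nu$ be an equilibrium state of $\varphi$, and let $\psi\in C^\gamma$ be real. Then $P(\varphi+t\psi)\ge P(\varphi)+t\int\psi\,d\nu$ for all real $t$. Therefore
\begin{equation}\label{eq_state}
\int\psi\,d\nu=\frac d{dt}\Big|_{t=0}\log\Lambda(\varphi+t\psi)=\ell_\varphi(\psi T_\varphi),
\end{equation}
by the first-order perturbation formula for a simple eigenvalue. This proves uniqueness. By \eqref{eq_comm},
$$\int\xi\,(\psi\circ f^n)\,d\nu=\ell_\varphi\big(\xi\,\Lambda(\varphi)^{-n}\LL_\varphi^n(\psi T_\varphi)\big),$$
so exponential mixing follows from \eqref{eq_perturb} and Lemma \ref{lem_mult}.

Finally, let $\nu$ be any invariant probability measure on $K$, and let $\psi$ be real with $\norm\psi_{C^\gamma}\le1$. By analyticity there is $t_0>0$, independent of $\psi$, such that for $|t|\le t_0$
$$h_\nu(f)+t\int\psi\,d\nu\le P(t\psi)\le\log\lambda+t\int\psi\,d\mu+Ct^2.$$
If $h_\nu(f)=\log\lambda$, then $\nu=\mu$. Otherwise the choice $t=\pm t_0\big(1-h_\nu(f)/\log\lambda\big)^{1/2}$ gives \eqref{eq_effective}.
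\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_gap}]
Let $\B_0$ be the closure of $\{\psi T:\psi\in C^\gamma\}$ in $\B$, and let
$$\B_1=\{h\in\B_0:\ \ell(\xi h)=0\text{ for all }\xi\in C^\gamma\}.$$
Both subspaces are closed and invariant under multiplication by $C^\gamma$. By \eqref{eq_comm} they are also invariant under $\LL$. We put $\B_\mu=\B_0/\B_1$, and we let $U$ be the operator induced by $\lambda^{-1}\LL$.

The formula $h(\xi)=\ell(\xi h)$ embeds $\B_\mu$ continuously in the dual of $C^\gamma$. By \eqref{eq_state}, it sends $\psi T$ to $\psi\mu$. Since $\lambda^{-1}\LL(\psi T)=(\psi\circ f)T$, items 1 and 2 follow from Lemma \ref{lem_mult} and Proposition \ref{prop_gap}.

By Corollary \ref{cor_ess}, the resolvent of $\lambda^{-1}g\LL$ is meromorphic on $\{|z|>\kappa\norm g_\infty\}$, with principal parts of finite rank. It preserves $\B_0$ and $\B_1$ for large $|z|$, and hence on the whole region, by analytic continuation. So the resolvent of $gU$ has the same properties there. This is item 3.
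\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_limit}]
We follow the method of Nagaev and Guivarc'h \cite{HH}. The integral \eqref{eq_char} equals $\lambda^{-n}\ell(\LL_{zg}^nT)$. By \eqref{eq_perturb}, for small complex $z$,
\begin{equation}\label{eq_expansion}
\int e^{zS_ng}d\mu=c(z)e^{n\beta(z)}+r_n(z),\qquad\beta(z)=\log\big(\Lambda(zg)/\lambda\big).
\end{equation}
All these functions are analytic, with $c(0)=1$, $r_n(0)=0$ and $|r_n|\le C\kappa_2^n$ for some $\kappa_2<1$. By the Schwarz lemma, $|r_n(z)|\le C|z|\kappa_2^n$. Differentiating \eqref{eq_expansion} at zero shows that $\beta'(0)=0$, and that $\sigma^2$ exists and equals $\beta''(0)$.

Assume $\sigma>0$, and put $\Phi_n(t)=\int e^{itS_ng}d\mu$. It follows that there is $t_1>0$ such that, for real $|t|\le t_1$,
\begin{equation}\label{eq_small}
\big|\Phi_n(t)-e^{-n\sigma^2t^2/2}\big|\le C\big(|t|+n|t|^3\big)e^{-n\sigma^2t^2/4}+C|t|\kappa_2^n.
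\end{equation}
Esseen's smoothing inequality \cite[XVI.3]{Fe} bounds the error in item 1 by
$$C\int_{-t_1}^{t_1}\big|\Phi_n(t)-e^{-n\sigma^2t^2/2}\big|\frac{dt}{|t|}+\frac C{t_1\sigma\sqrt n}=O(n^{-1/2}).$$

For item 2, let $t\ne0$ be real and put $U_t=e^{itg}U$. We claim that the spectral radius of $U_t$ is less than one. Its essential spectral radius is at most $\kappa$. For $\psi,\xi\in C^\gamma$ we have
$$\big|U_t^n(\psi\mu)(\xi)\big|=\Big|\int e^{itS_ng}(\psi\circ f^n)\,\xi\,d\mu\Big|\le\norm\psi_\infty\norm\xi_{L^1(\mu)}.$$
The measures $\psi\mu$ are dense and the functions $\xi$ separate points. By the elementary fact of Section \ref{sec_spectrum}, an eigenvalue $z$ with $|z|\ge1$ must have modulus one and no Jordan block. Its spectral projector $\Pi_z$ is then the limit of the Ces\`aro averages of $z^{-n}U_t^n$. Choose $\psi$ with $\Pi_z(\psi\mu)\ne0$. The inequality above shows that $\Pi_z(\psi\mu)=u\mu$ for some nonzero $u\in L^\infty(\mu)$. By density, $(U_th)(\xi)=h\big((e^{itg}\xi)\circ f^{-1}\big)$ for every $h\in\B_\mu$. Hence $e^{itg}\,u\circ f=zu$. Since $\mu$ is ergodic, $|u|$ is constant, so $g$ is arithmetic. This contradiction proves the claim.

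As $U_t$ is norm continuous in $t$, the claim implies that $\Phi_n(t)$ decays exponentially, uniformly on compact subsets of $\R\setminus\{0\}$. Let $\phi$ be a continuous integrable function on $\R$ whose Fourier transform has compact support. Fourier inversion and \eqref{eq_small} then give, uniformly in $x$,
$$\sigma\sqrt{2\pi n}\int\phi(S_ng-x)\,d\mu-e^{-x^2/(2n\sigma^2)}\int_\R\phi\longrightarrow0.$$
The indicator function of $J$ lies between two such functions whose integrals are arbitrarily close \cite{Va}. This proves item 2.

Finally, for small real $t$, \eqref{eq_expansion} gives
$$\frac1n\log\int e^{tS_ng}d\mu\longrightarrow\beta(t)=P(tg)-\log\lambda,$$
and $\beta$ is smooth and strictly convex near zero. In this situation the local large deviation theorem \cite{PS} states that $\frac1n\log\mu\{S_ng>na\}\to\beta(t)-ta$, whenever $a=\beta'(t)$ with $t>0$ small. Since $P$ is convex, this $t$ realizes the supremum in item 3.
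\end{proof}

\appendix
\section{Technical results}\label{app}

\begin{proof}[Proof of Lemma \ref{lem_rules}]
Item a) and the statement on pullbacks follow at once from the definition. The identity $[\eta\wedge\eta']=[\eta]\wedge[\eta']$ shows that products of positive forms are positive, and it gives b). For d), expand $\Psi$ in a unitary coframe $(e_j)$ and use $\Omega^a=a!\sum_{|I|=a}[e_I]$.

For pushforwards we need a dual description. On a manifold of dimension $D$, the wedge product identifies $(a,0)$-covectors with linear forms on the space of $(D-a,0)$-covectors. A real $(a,a)$-covector $S$ then becomes the Hermitian form $\alpha\mapsto S\wedge[\alpha]$, and $S$ is positive exactly when this form is semidefinite positive. We claim that $R\prec(S,S')$ if and only if
\begin{equation}\label{eq_CS}
|R\wedge\alpha\wedge\bar\beta|^2\le\big(S\wedge[\alpha]\big)\big(S'\wedge[\beta]\big)
\end{equation}
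for all covectors $\alpha$ and $\beta$ of bidegrees $(D-a,0)$ and $(D-b,0)$.

One implication is the Cauchy-Schwarz inequality. Conversely, \eqref{eq_CS} says that $R$ is a sesquilinear form of norm at most one between the Hilbert spaces defined by $S$ and $S'$. Its singular value decomposition is the required expression $\sum_j\eta_j\wedge\bar\zeta_j$.

Now let $\pi\colon X\times X\to X$ be a projection. We apply the dual descriptions to $\pi^*\alpha$ and $\pi^*\beta$, and integrate over a fibre. This gives the positivity of $\pi_*S$ and $\pi_*S'$. With the Cauchy-Schwarz inequality for integrals, it also gives \eqref{eq_CS} for $\pi_*R$, $\pi_*S$ and $\pi_*S'$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_smoothing}]
Let $\pi_1,\pi_2$ be the projections of $X\times X$, and put $\tilde\omega=\pi_1^*\omega+\pi_2^*\omega$.

\medskip\noindent\textit{STEP 1: The operators.}\\
For small $t>0$, the map $\iota_t(x,y)=(x,\exp_x(ty))$ embeds the unit ball bundle of $TX$ in $X\times X$. Given a smooth form $\Psi$ with compact support in the open unit ball bundle, put
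$$\Psi_t=(\iota_t)_*\Psi,\qquad\mathcal I_t^\Psi R=\pi_{1*}(\Psi_t\wedge\pi_2^*R).$$
Let $\Theta$ be a Thom form of $TX$ with such a support. Let $\Xi$ be its contraction with the radial vector field. We set $P_t=\mathcal I^\Theta_t$ and $Q_t=\mathcal I^\Xi_t$.

The form $\Theta$ is closed of degree $2k$, and $\Xi$ has degree $2k-1$. Hence $dP_t=P_td$ and $dQ_t+Q_td=\mathcal I_t^{d\Xi}$. Cartan's formula gives $t\,\partial_t\Theta_t=-d\Xi_t$. Moreover, $P_tR$ is the fibre integral of $\Theta\wedge(\pi_2\circ\iota_t)^*R$. This is smooth in $t$ up to $t=0$, where it equals $R$. Integrating in $t$, we obtain \eqref{eq_homotopy}.

The form $\Psi_t$ is supported within distance $t$ of the diagonal, and $|\Psi_t|_{\tilde\omega}\le C_\Psi t^{-\deg\Psi}$. So $\mathcal I_t^\Psi$ has norm $O(t^{2k-\deg\Psi})$ on $L^1$. To prove \eqref{eq_Q}, it remains to show that $\mathcal I_t^\Psi$ is bounded for $M$, uniformly in $t$.

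\medskip\noindent\textit{STEP 2: K\"ahler forms concentrated on the diagonal.}\\
We follow \cite[Section 2]{DP}. Cover $X$ by finitely many charts $z_j\colon V_j\to\C^k$, $j\ge1$, and put $\zeta_j(x,x')=z_j(x')-z_j(x)$. Let $\vartheta_j$ be smooth real functions with compact support in $V_j\times V_j$. Let $\vartheta_0$ be a smooth real function that vanishes near the diagonal, and put $\zeta_0=1$. We choose them so that $\sum_{j\ge0}\vartheta_j^2>0$ everywhere.

The function $\varrho=\sum_{j\ge0}\vartheta_j^2|\zeta_j|^2$ is comparable to $\dist(x,x')^2$, and $|\zeta_j|^2\le C\varrho$ on $\supp\vartheta_j$. For each component $\zeta$ of each $\zeta_j$, put $\eta=\vartheta_j\,d\zeta+2\zeta\,\partial\vartheta_j$. A direct computation gives
\begin{gather*}
\partial(\vartheta_j^2|\zeta|^2)=\vartheta_j\bar\zeta\,\eta,\\
i\partial\bar\partial(\vartheta_j^2|\zeta|^2)=[\eta]+2|\zeta|^2\big(\vartheta_j\,i\partial\bar\partial\vartheta_j-i\partial\vartheta_j\wedge\bar\partial\vartheta_j\big).
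\end{gather*}
Summing over all components, we get $i\partial\bar\partial\varrho\ge\sum[\eta]-C\varrho\,\tilde\omega$. By the Cauchy-Schwarz inequality, $i\partial\varrho\wedge\bar\partial\varrho\le\varrho\sum[\eta]$. Therefore
$$i\partial\bar\partial\log(t^2+\varrho)\ge\frac{t^2}{(t^2+\varrho)^2}\sum[\eta]-C\tilde\omega.$$
For a large constant $A$, independent of $t$, the form $\Omega_t=A\tilde\omega+i\partial\bar\partial\log(t^2+\varrho)$ is thus K\"ahler.

Where $\dist(x,x')\le t$, we have $\varrho\le Ct^2$ and $\eta=\vartheta_j\,d\zeta+O(t)$. After increasing $A$, the metric $\Omega_t$ is therefore at least $\tilde\omega+C^{-1}t^{-2}\sum_{j\ge1}\vartheta_j^2|d\zeta_j|^2$ on this region. Also $t^{-1}\zeta_j\circ\iota_t(x,y)=dz_j(y)+O(t)$ in the $C^1$ norm. It follows that, for small $t$, the pullback of the metric $\Omega_t$ by $\iota_t$ is bounded below by a fixed Riemannian metric on the closed unit ball bundle. In other words,
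$$|\Psi_t|_{\Omega_t}\le C_\Psi.$$

\medskip\noindent\textit{STEP 3: The bound for $M$.}\\
Let $R\prec(S,S')$ with $S$ and $S'$ closed. Let $\Psi_t^{a,b}$ be a component of $\Psi_t$. By Step 2 and Lemma \ref{lem_rules},
$$\pi_{1*}(\Psi_t^{a,b}\wedge\pi_2^*R)\prec\Big(C_\Psi\,\pi_{1*}(\Omega_t^a\wedge\pi_2^*S),\ C_\Psi\,\pi_{1*}(\Omega_t^b\wedge\pi_2^*S')\Big).$$
The two forms on the right are closed and positive. Their masses are cohomological, so they do not change if we replace $\Omega_t$ by $A\tilde\omega$. Hence they are at most $C_\Psi m(S)$ and $C_\Psi m(S')$. We conclude that $M(\mathcal I_t^\Psi R)\le C_\Psi M(R)$, as required.
\end{proof}

\end{document}
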